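\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb C}\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CL}{\mathcal L}\newcommand{\CLL}{\overline{\mathcal L}}
\newcommand{\OL}{\overline L}\newcommand{\OH}{\overline H}
\newcommand{\wt}{\widetilde}\newcommand{\wh}{\widehat}
\newcommand{\an}{\mathrm{an}}\newcommand{\Sym}{\mathrm{Sym}}
\renewcommand{\Im}{\operatorname{Im}}\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\div}{\operatorname{div}}

\title{The relative Bogomolov conjecture at unstable boundary points}
\author{Claude}
\date{Autonomous unpublished manuscript}

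\begin{document}
\maketitle

\section{Introduction}

Ullmo \cite{Ull} and Zhang \cite{Zha1} proved the Bogomolov conjecture by
means of the equidistribution theorem of Szpiro--Ullmo--Zhang \cite{SUZ}.
Zhang \cite{Zha2} then proposed a version in families. It predicts that a
non-torsion section of a family of abelian varieties over a curve, with
simple generic fiber of dimension at least $2$, has only finitely many
specializations of small height. Dimitrov--Gao--Habegger
\cite[Conj.~1.2]{DGH} stated the general conjecture for subvarieties of
abelian schemes. After a base change to the subvariety, it reads as follows.

\begin{conj}[relative Bogomolov conjecture]\label{RBC}
Let $A\to S$ be an abelian scheme of relative dimension $g$ over a variety of
dimension $n<g$ over $\overline\QQ$. Let $P$ be a section whose multiples are
Zariski dense in $A$. Then for some $\epsilon>0$, the set of
$s\in S(\overline\QQ)$ with $\hat h(P(s))<\epsilon$ is not Zariski dense.
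\end{conj}

The analogue for torsion points was proved by Masser--Zannier \cite{MZ} over
curves and by Gao--Habegger \cite{GH} in general. For small points,
DeMarco--Mavraki \cite{DM} treated products of two elliptic surfaces, and
K\"uhne \cite{Kuh} treated fibered products of families of elliptic curves.
There are also results for fiber powers, which lead to uniform Mordell--Lang
theorems; see \cite{HLY} for a recent one. The general conjecture is open
(cf.\ \cite{Xue}). The equidistribution method compares two measures, which
come from two different quotients or from a difference map. Neither is
available for a section of a family with irreducible monodromy.

In this paper we prove the conjecture for a class of sections of exactly such
families, in every pair of dimensions $1\le n<g$. The hypothesis concerns the
limit of the section at a single point of the boundary of $S$. We work with
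the adelic line bundles of Yuan--Zhang \cite{YZ}, and the result is a bigness
theorem in their sense. It falls short of the full conjecture: it says nothing
when $S$ is projective, or when the limit of the section is torsion at every
boundary point.

\subsection{The limit Betti map}\label{sec limit}

Let $S$ be a smooth, geometrically integral, quasi-projective variety of
dimension $n\ge1$ over a number field $K$. Let $\pi:A\to S$ be an abelian
scheme of relative dimension $g$, let $L$ be a symmetric, rigidified and
relatively ample line bundle on $A$, and let $P\in A(S)$. By
\cite[Thm.~6.1.1, Thm.~6.1.3]{YZ}, $L$ extends to a nef adelic line bundle
$\OL$ with $[2]^*\OL\simeq4\OL$. Put
$$\OH=P^*\OL.$$
Its height function is $s\mapsto\hat h(P(s))$.

Fix an embedding $\sigma:K\to\CC$, and write $S^\an$, $A^\an$ for the
resulting complex manifolds. Locally on $S^\an$, a rational symplectic basis
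for the Riemann form of $L$ gives a lattice $\Lambda\subset\QQ^{2g}$ and a
holomorphic map $\tau$ to the Siegel space with
\begin{equation}\label{uniformization}
A_s=\CC^g/\{a+\tau(s)b:(a,b)\in\Lambda\}.
\end{equation}
Let $p(s)\in\CC^g$ be a holomorphic lift of $P(s)$. The \emph{Betti map}
$\beta=(a,b)$, with values in $\RR^{2g}$, is defined by $p=a+\tau b$.

By a \emph{boundary point of codimension $m$ and toric rank $t$}, we mean an
open subset $(\Delta^*)^m\times\Delta^{n-m}$ of $S^\an$, with $m\geq 1$ and
coordinates $(q,u)$, on whose universal cover we can take
$$\tau=\sum_{i=1}^m w_iB_i+\tau_0(q,u),\qquad p=p(q,u),\qquad
q_i=e^{2\pi\sqrt{-1}\,w_i}.$$
Here $\tau_0$ and $p$ are holomorphic on $\Delta^n$. The $B_i$ are rational
positive semi-definite matrices, supported in the upper left $t\times t$
block, and their sum is positive definite on that block. The lower right
$(g-t)\times(g-t)$ block of $\Im\tau_0(0)$ is positive definite. This is the
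usual local form of a semi-abelian degeneration along a normal crossing
divisor (cf.\ \cite[Ch.~III]{FC}) to which $P$ extends. We only use these
formulas.

Replacing $\tau_0(q,u)$ and $p(q,u)$ by $\tau_0(0,u)$ and $p(0,u)$ gives the
nilpotent orbit in the sense of Schmid \cite{Sch}. We call its Betti map
$\beta^\infty(w,u)$ the \emph{limit Betti map}. It is real-analytic on the
connected domain where all $\Im w_i$ are large and $u$ is small. We say that
$\beta^\infty$ is \emph{non-degenerate} if its generic rank is $2n$. We say
that it is \emph{unstable} if there is a surjective linear map
$\chi:\QQ^{2g}\to\QQ^h$, with $h\ge1$, satisfying one of the following at a
general point $s$:
\begin{enumerate}
\item[(a)] the image of $d_s(\chi\beta^\infty)$ has dimension less than $hn/g$;
\item[(b)] the span of this image and the vector $\chi\beta^\infty(s)$ has
dimension at most $hn/g$.
\end{enumerate}
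The map $\chi$ is not required to be compatible with the monodromy or with the
Hodge structure.

\subsection{Main results}

\begin{thm}[bigness]\label{main}
Assume that $n<g$ and that $\pi_1(S^\an)$ acts irreducibly on $H_1(A_s,\RR)$.
Assume that at some boundary point the limit Betti map is non-degenerate and
unstable. Then $\OH$ is big; that is, $\OH^{\,n+1}>0$.

Consequently, for every adelic line bundle $\overline M$ on $S$, there are
$\epsilon>0$ and a non-empty Zariski open subset $S'\subset S$ such that
$$\hat h(P(s))\ge\epsilon\max\{1,h_{\overline M}(s)\},\qquad
\forall\,s\in S'(\overline K).$$
In particular, Conjecture \ref{RBC} holds for $P$.
\end{thm}

Instability is often automatic.

\begin{thm}\label{cases}
A limit Betti map is unstable in each of the following cases:
\begin{enumerate}
\item $gm>nt$; this includes every corner ($m=n$) of toric rank $t<g$;
\item $m=n$, $t=g$, and $\Im\tau_0(0)\in\RR B_1+\cdots+\RR B_n$.
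\end{enumerate}
At a corner, it is non-degenerate if and only if $B_1b,\dots,B_nb$ are
linearly independent for some value $(a,b)$ of $\beta^\infty$.
\end{thm}

The condition on $\tau_0$ in (2) holds if the leading coefficients of the
multiplicative periods have absolute value $1$. Over curves we obtain the
following case of Zhang's conjecture.

\begin{cor}\label{curves}
Assume that $n=1$, $g\ge2$, and that the monodromy is irreducible. Assume that
at some boundary point, the limit of $P$ is outside the maximal compact
subgroup of the limit semi-abelian variety. If that variety is a torus, assume
also that $\Im\tau_0(0)\in\RR B_1$. Then for some $\epsilon>0$, only finitely
many $s\in S(\overline K)$ satisfy $\hat h(P(s))<\epsilon$.
\end{cor}

\subsection{Idea of the proof}

For a large integer $R$, we polarize the total space by
$\CLL=\OL+R^2\pi^*\OH$, and consider a set of multiples $jP$ with $j$ close to
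$R^2$. Near the boundary point, instability confines these multiples to a thin
tube. An arithmetic volume estimate gives a section of a power of $\CLL$ that
is exponentially small on the tube. If $S$ had a generic sequence of small
points, this section would vanish to high order along each $jP$. In the
interior of $S$, irreducibility of the monodromy spreads the same multiples
out evenly, and so high an order is impossible.

The scheme of auxiliary section, extrapolation and zero estimate is that of
the effective Bogomolov theorems of David--Philippon \cite{DP},
Amoroso--David \cite{AD} and Galateau \cite{Gal}. Perturbing a metric to
produce small sections comes from \cite{SUZ}. The argument needs a zero
estimate with the optimal exponent (Proposition \ref{zero}). We obtain it by
counting Lelong numbers, as in Bombieri \cite{Bom}, and we control the spacing
of the multiples by the non-divergence theorem of Kleinbock--Margulis
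\cite{KM}. The supermodularity argument that verifies its hypothesis is
borrowed from Aka--Breuillard--Rosenzweig--de Saxc\'e \cite{ABRS}.

\subsection{Notation and terminology}

We follow \cite{YZ} for adelic line bundles, and write tensor products
additively. The geometric part of $\overline M$ is $\wt M$, with intersection
numbers taken over $K$. For a function $\psi$ on the complex points,
$\overline M(\psi)$ is obtained by multiplying the archimedean metrics by
$e^{-\psi}$. Its curvature is $c_1(\overline M)+dd^c\psi$.

Enlarging $K$, we assume that $\sigma$ is not real. A compactly supported
function on $A^\an$ is extended to $\bar\sigma$ by conjugation and to the
other embeddings by zero. We put $d=g+n$. The letters $C,c$ denote positive
constants that may change from line to line. They never depend on the
parameters $R$ and $k$.

\section{Adelic line bundles on the total space}

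This section recalls the curvature of $\OL$ and proves two facts about
sections of $\CLL$.

\subsection{The Betti form}

In the coordinates \eqref{uniformization}, write $z=a+\tau b$ and $x=(a,b)$.
Then $(s,x)$ identifies $A^\an$ locally over $S^\an$ with
$S^\an\times\RR^{2g}/\Lambda$. The curvature of $\OL$ is the Betti form
(cf.\ \cite[\S6.2]{YZ})
\begin{equation}\label{betti}
\omega=\sum_i da_i\wedge db_i
=\frac{\sqrt{-1}}2\,{}^t\theta\,(\Im\tau)^{-1}\wedge\bar\theta,\qquad
\theta=da+\tau\,db=dz-d\tau\,b.
\end{equation}
Since $\theta$ has type $(1,0)$, we have $dx(\sqrt{-1}\,\xi)=I_s\,dx(\xi)$,
where $I_s$ is the complex structure on $\RR^{2g}$ defined by $\tau(s)$.
Therefore $dd^cx$ is a constant multiple of $dI_s\wedge dx$.

The curvature $\omega_P=P^*\omega$ of $\OH$ is positive definite exactly where
$\beta$ is an immersion. We call $P$ \emph{non-degenerate} if this happens
somewhere, and we assume so in the rest of this section. By
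\cite[Lem.~5.4.4]{YZ}, $\wt H^n=\int\omega_P^n>0$. Denote by $\mu$ the
probability measure $\omega_P^n/\wt H^n$.

For a positive integer $R$, put
$$\CLL=\OL+R^2\pi^*\OH,\qquad\Omega=\omega+R^2\pi^*\omega_P.$$
The adelic line bundle $\CLL$ is nef and has curvature $\Omega$. As
$\omega^{g+1}=0$, we have
$\Omega^d=\binom dgR^{2n}\omega^g\wedge\pi^*\omega_P^n$. Hence
\begin{equation}\label{degree}
\wt\CL^d=\int_{A^\an}\Omega^d=CR^{2n},
\end{equation}
and $\Omega^d/\wt\CL^d$ is the integral over $\mu$ of the Haar probability
measures of the fibers.

\subsection{Sections that are small on a thin set}

\begin{lem}\label{small}
Let $U\subset S^\an$ be a coordinate ball with $\omega_P>0$ on $\overline U$.
Let $\phi_0$ and $\vartheta<2^{-d-2}$ be positive rational numbers. Let
$\phi:A^\an\to[0,\phi_0]$ be smooth, with compact support in $\pi^{-1}(U)$,
and with
$$-\Omega/2\le dd^c\phi\le\Omega/2.$$
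Assume that the support meets each fiber in a set of Haar measure at most
$\vartheta$. Put $\kappa=2^{d+2}\phi_0\vartheta$. Then $k\,\CLL(\kappa-\phi)$
has a nonzero effective section for some $k\ge1$.
\end{lem}

\begin{proof}
We first show that $\CLL(\phi_0-\phi)$ is nef. By definition, there is a
strongly nef $\overline M$ such that $\CLL'=\CLL+\frac1l\overline M$ is
strongly nef for all $l\ge1$. It suffices to show that $\CLL'(\phi_0-\phi)$ is
strongly nef.

Write $\CLL'$ as a limit of nef models $\CLL_i$. Over $\overline U$, its
metric is that of $\CLL_i(u_i)$, where $|u_i|<\epsilon_i$ and
$\epsilon_i\to0$. Choose a smooth function $\eta$ on $\overline U$ equal to
$1$ near $\pi(\operatorname{supp}\phi)$ and to $-1$ near $\partial U$. Put
$$\psi_i=\max\{u_i+\epsilon_i\eta,\,0\}-\phi$$
over $U$, and $\psi_i=0$ elsewhere. This function is continuous.

Near the support of $\phi$, the metric of $\CLL_i(\psi_i)$ is that of
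$\CLL'(\epsilon_i-\phi)$, which is semipositive. Elsewhere over $U$, its weight
is the maximum of the weights of $\CLL_i$ and $\CLL'(\epsilon_i\eta)$. Both are
plurisubharmonic for large $i$, because $\Omega>0$ over $\overline U$. Since
$\phi_0+\psi_i\ge0$, the models $\CLL_i(\phi_0+\psi_i)$ are nef. They converge
to $\CLL'(\phi_0-\phi)$, because $\psi_i+\phi\to0$ uniformly.

By the Hilbert--Samuel formula \cite[Thm.~5.2.2]{YZ}, the volume of
$\CLL(\phi_0-\phi)$ is its top self-intersection number. Subtracting the
constant $\phi_0-\kappa$ and applying \cite[Prop.~5.2.3]{YZ}, we get
$$\wh{\mathrm{vol}}(\CLL(\kappa-\phi))\ge\CLL(\kappa-\phi)^{d+1}.$$
The right-hand side equals
$$\CLL^{d+1}+(d+1)[K:\QQ]\,\kappa\,\wt\CL^d
-2\sum_{i=0}^d\int_{A^\an}\phi\,\Omega^i(\Omega-dd^c\phi)^{d-i}.$$
The first term is non-negative by nefness. Each integral is at most
$2^d\phi_0\vartheta\,\wt\CL^d$. So the volume is positive.
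\end{proof}

\subsection{The mass of a divisor}

\begin{lem}\label{mass}
Let $f\in H^0(A,k\CL)$ be nonzero and effective for the geometric part
$k\wt\CL$. Then
$$\int_{\div(f)^\an}\Omega^{d-1}\le CkR^{2n}.$$
\end{lem}

\begin{proof}
Write $\div(f)=\sum m_iW_i$ on $A$. The compactified divisor of $f$ is a limit
of effective model divisors $\mathcal D$ that restrict to $\div(f)$. On a
normal projective model, $\mathcal D-\sum m_i\overline W_i$ is an effective
Weil divisor. Thus
$\sum m_i\,\overline W_i\cdot\mathcal M^{d-1}\le\mathcal D\cdot\mathcal M^{d-1}$
for every nef model line bundle $\mathcal M$.

Passing to limits gives the same inequality for the compactified divisor of
$f$, first against strongly nef classes and then against nef ones. Hence
$\sum m_i(\wt\CL|_{W_i})^{d-1}\le k\wt\CL^d$. By \cite[Lem.~5.4.4]{YZ}, the
left-hand side is the integral in the statement. Now apply \eqref{degree}.
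\end{proof}

\section{A zero estimate}

Here we bound the order to which a section of $k\CL$ can vanish along a set of
consecutive multiples of $P$. Throughout the section, $n<g$, the monodromy is
irreducible, and $P$ is non-degenerate. The boundary plays no role.

Fix a real number $\delta\ge0$ such that
\begin{equation}\label{delta}
\nu_0:=\frac{2n+\delta}{2g}<1-\delta,
\end{equation}
and put
$$J=\{j\in\ZZ:R^2\le j<R^2+R^\delta\}.$$

\begin{prop}[zero estimate]\label{zero}
Let $R$ be large. Let $f\in H^0(A,k\CL)$ be nonzero and effective for
$k\wt\CL$. If $f$ vanishes to order at least $T$ along the section $jP$ for
every $j\in J$, then
$$T\le CkR^{-2\nu_0}.$$
\end{prop}

The exponent is the one predicted by counting conditions and unknowns.

\subsection{Lattices attached to the Betti map}

We use the following result of Kleinbock--Margulis. A function $F$ is
\emph{$(C,\alpha)$-good} on an open subset of a Euclidean space if, for all
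balls $B$ in it and all $\epsilon>0$, the set where $|F|<\epsilon\sup_B|F|$
occupies at most the proportion $C\epsilon^\alpha$ of $B$. By
\cite[Prop.~3.4]{KM}, all members of a fixed finite-dimensional space of
real-analytic functions are $(C,\alpha)$-good near a given point, with common
$C$ and $\alpha$.

\begin{thm}[{\cite[Thm.~5.2]{KM}}]\label{KM}
Let $B$ be a ball, and let $\wt B$ be the concentric ball with $3^l$ times its
radius. Let $G:\wt B\to\mathrm{GL}_l(\RR)$ be continuous, and let
$0<\varrho\le1/l$. Assume that for every nonzero primitive sublattice
$\Gamma\subset\ZZ^l$, the covolume of $G(s)\Gamma$ is $(C,\alpha)$-good on
$\wt B$ and has supremum at least $\varrho$ on $B$. Then for
$\epsilon\le\varrho$, the points $s\in B$ for which $G(s)\ZZ^l$ contains a
nonzero vector of norm less than $\epsilon$ occupy at most the proportion
$C'(\epsilon/\varrho)^\alpha$ of $B$. Here $C'$ depends only on $C$, $l$ and
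$\dim B$.
\end{thm}

Where $\beta$ is an immersion, let $V(s)\subset\RR^{2g}$ be the image of
$d_s\beta$. It has dimension $2n$.

\begin{lem}\label{lattice}
There are a ball $U_0\subset S^\an$, near whose closure $\beta$ is an
embedding, and a number $\epsilon_0>0$ with the following property. Suppose
that
$$\lambda_1\ge\lambda_2\ge\lambda_3>0,\qquad\lambda_2\ge1,\qquad
\lambda_1^{2n}\lambda_2\lambda_3^{2g-2n}\le\epsilon_0.$$
Then for all $s$ in a subset of $U_0$ of at least half its Lebesgue measure,
no nonzero $(\gamma,j)\in\Lambda\times\ZZ$ satisfies
\begin{equation}\label{box}
|j|\le\lambda_2,\qquad
\gamma+j\beta(s)\in\{v+v':v\in V(s),\ |v|\le\lambda_1,\ |v'|\le\lambda_3\}.
\end{equation}
\end{lem}

\begin{proof}
Put $\varepsilon=(\lambda_1^{2n}\lambda_2\lambda_3^{2g-2n})^{1/(2g+1)}\le1$ and
$\lambda_i'=\lambda_i/\varepsilon$. On a small ball, choose real-analytic
orthonormal frames of $V(s)$ and $V(s)^\perp$. They define an invertible
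real-analytic matrix $M(s)$, by
$$M(s)(\gamma,j)=\bigl(\mathrm{pr}_{V(s)}(\gamma+j\beta(s)),\ j,\
\mathrm{pr}_{V(s)^\perp}(\gamma+j\beta(s))\bigr)
\in\RR^{2n}\oplus\RR\oplus\RR^{2g-2n}.$$
Let $G(s)$ be $M(s)$ followed by division of the three blocks by
$\lambda_1',\lambda_2',\lambda_3'$. It sends a solution of \eqref{box} to a
vector of norm at most $C\varepsilon$.

The squared covolumes of the lattices $G(s)\Gamma$ are linear combinations of
products of two minors of $M(s)$. So the covolumes are uniformly good near the
center of the ball, and we take $U_0$ small accordingly. By Theorem \ref{KM},
it remains to bound their suprema on $U_0$ from below, uniformly in $\Gamma$
and in the $\lambda_i$.

\medskip\noindent\emph{Step 1. Invariant subspaces.}
Continue $\beta$ analytically to the universal cover of $S^\an$. For
$\alpha\in\pi_1(S^\an)$, we have $\beta(\alpha s)=\alpha\beta(s)+c_\alpha$ with
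$c_\alpha\in\Lambda$. Let $\alpha$ act on $E=\RR^{2g}\oplus\RR$ by
$(\gamma,j)\mapsto(\alpha\gamma-jc_\alpha,j)$. We claim that the only invariant
subspaces are $0$, $E_0=\RR^{2g}\oplus0$ and $E$.

By irreducibility, any other one is a line spanned by a fixed vector
$(\gamma_0,1)$. The equations for $\gamma_0$ are linear over $\QQ$, so we may
take $\gamma_0$ rational, say $l\gamma_0\in\Lambda$. The map $\beta+\gamma_0$
is equivariant. Thus for each $l'\ge1$, the map $l(\beta+\gamma_0)/l'$ defines
a holomorphic section $Q$ of $A^\an$ with $l'Q=lP$. This section is algebraic,
since $[l']$ is finite \'etale.

The monodromy has no invariant vector, so $A$ has no constant part. By the
Lang--N\'eron theorem, $A(\CC(S))$ is finitely generated. Hence the infinitely
divisible element $lP$ is zero, which contradicts non-degeneracy.

\medskip\noindent\emph{Step 2. Semistability.}
Consider the subspaces
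$$V_1(s)=V(s)\oplus0\ \subset\
V_2(s)=\{(\gamma,j):\gamma+j\beta(s)\in V(s)\}$$
of $E$. Both are equivariant under the monodromy. For a real subspace
$W\subset E$, let $a_i(W)$ be the minimum of $\dim(W\cap V_i(s))$. It is
attained off a proper real-analytic subset of the universal cover. So $a_i$ is
invariant under the monodromy, and it is supermodular:
$$a_i(W+W')+a_i(W\cap W')\ge a_i(W)+a_i(W').$$
The same holds for
$$\Psi(W)=a_1(W)\log\frac{\lambda_1'}{\lambda_2'}
+a_2(W)\log\frac{\lambda_2'}{\lambda_3'}+\dim W\cdot\log\lambda_3'.$$
The subspaces that maximize $\Psi$ are therefore closed under sums, and the
largest of them is invariant. We have
$$\Psi(0)=\Psi(E)=0,\qquad\Psi(E_0)=-\log\lambda_2'\le0.$$
By Step 1, $\Psi(W)\le0$ for every $W$.

\medskip\noindent\emph{Step 3. Covolumes.}
Decompose the exterior algebra of $\RR^{2n}\oplus\RR\oplus\RR^{2g-2n}$ by
tridegree. Let $\mathcal I$ be the set of tridegrees $(i_1,i_2,i_3)$ with
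$\lambda_1'^{\,i_1}\lambda_2'^{\,i_2}\lambda_3'^{\,i_3}\le1$. Let $w$ be a unit
Pl\"ucker vector of $W$. For general $s\in U_0$, a basis of $W$ adapted to
$V_1(s)\subset V_2(s)$ shows that $M(s)w$ has a nonzero component of tridegree
$$\bigl(a_1(W),\ a_2(W)-a_1(W),\ \dim W-a_2(W)\bigr).$$
By Step 2, this tridegree belongs to $\mathcal I$.

Thus the supremum over $\overline U_0$ of the norm of the
$\mathcal I$-component of $M(s)w$ is a positive continuous function on each
real Grassmannian. These are compact, and there are only finitely many possible
sets $\mathcal I$. So the function has a positive lower bound independent of
the $\lambda_i$. Passing from $M(s)$ to $G(s)$ does not decrease the
$\mathcal I$-component. Finally, the Pl\"ucker vectors of nonzero sublattices of
$\Lambda\times\ZZ$ have norm bounded below. This gives the required bound.
\end{proof}

\subsection{Proof of Proposition \ref{zero}}

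Put $r=c_1R^{-\nu_0}$, where $c_1>0$ is a small constant. Let $s_0\in U_0$ and
$x_0=(a_0,b_0)\in\RR^{2g}$. The holomorphic map
$$(s,\zeta)\longmapsto(s,\ a_0+\tau(s)b_0+\zeta)$$
embeds the ball $R^2|s-s_0|^2+|\zeta|^2<r^2$ in $A^\an$. Denote the image by
$B(s_0,x_0)$. On it we have $|x-x_0|\le Cr$ and
$\theta=d\zeta-d\tau\,(b-b_0)$. By \eqref{betti}, $\Omega$ is comparable there
to the Euclidean metric $R^2|ds|^2+|d\zeta|^2$, uniformly in $R$ and in the
center. If $f$ has multiplicity at least $T$ at the center, Lelong's inequality
gives
\begin{equation}\label{lelong}
\int_{\div(f)\cap B(s_0,x_0)}\Omega^{d-1}\ge cTr^{2d-2}.
\end{equation}

Suppose that $B(s,j\beta(s))$ and $B(s',j'\beta(s'))$ meet, with $s,s'\in U_0$
and $j,j'\in J$. Then $|s-s'|\le2r/R$, and
$$\gamma+j\beta(s)-j'\beta(s')=O(r)$$
for some $\gamma\in\Lambda$. Since $j'\le2R^2$, Taylor's formula gives
$$\gamma+(j-j')\beta(s)=j'\,d_s\beta(s'-s)+O(r),$$
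and the first term on the right has norm $O(Rr)$. Hence $(\gamma,j-j')$
satisfies \eqref{box} with
$$\lambda_1=C_1Rr,\qquad\lambda_2=R^\delta,\qquad\lambda_3=C_1r,$$
where $C_1$ does not depend on $c_1$. We have
$\lambda_1^{2n}\lambda_2\lambda_3^{2g-2n}=(C_1c_1)^{2g}$, which is at most
$\epsilon_0$ if $c_1$ is small. By \eqref{delta}, the other hypotheses of Lemma
\ref{lattice} hold for large $R$.

Let $U_0'$ be the subset given by that lemma. If $s\in U_0'$, then $\gamma=0$
and $j=j'$. Then $R^2|\beta(s)-\beta(s')|=O(r)$, and so
$|s-s'|\le C_2r/R^2$.

Choose a maximal subset $\Sigma\subset U_0'$ whose points have mutual distances
greater than $C_2r/R^2$. Then $\#\Sigma\ge c(R^2/r)^{2n}$, and the balls
$B(s,j\beta(s))$ with $(s,j)\in\Sigma\times J$ are pairwise disjoint. Summing
\eqref{lelong} and applying Lemma \ref{mass}, we obtain
$$cR^\delta(R^2/r)^{2n}\,Tr^{2d-2}\le CkR^{2n}.$$
Since $R^{2n+\delta}r^{2g}=c_1^{2g}$, this says that $T\le Ckr^2$. \qed

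\section{Small sections and small points}

We now assume the hypotheses of Theorem \ref{main}. We construct a section that
contradicts Proposition \ref{zero} unless $\OH$ is big.

\subsection{Estimates near the boundary}

We measure lengths by the Euclidean metrics in the coordinates $s=(w,u)$ and
$x$.

\begin{lem}\label{boundary}
For every large real number $\ell$, there is a ball $U_\ell$ of radius
$\ell^{-C}$ in the coordinates $(w,u)$ such that the following hold near its
closure:
\begin{enumerate}
\item $\beta$, $\beta^\infty$, $I_s$ and their derivatives of order at most $2$
are bounded by $\ell^C$;
\item $|\beta-\beta^\infty|\le e^{-c\ell}$;
\item $\omega$ and $\omega_P$ are comparable to $|dx|^2$ and $|ds|^2$
respectively, up to a factor $\ell^C$.
\end{enumerate}
In particular, $P$ is non-degenerate.
\end{lem}

\begin{proof}
Choose a point $(w^*,u^*)$ at which $\beta^\infty$ is an immersion, and put
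$$s_\ell=(\Re w^*+\sqrt{-1}\,\ell\Im w^*,\ u^*).$$
On a ball of fixed small radius around $s_\ell$, we have $|\tau|\le C\ell$ and
$\Im\tau\ge c$. The functions $\tau$ and $p$ and their derivatives differ from
those of the nilpotent orbit by $O(e^{-c\ell})$. The formulas
\begin{equation}\label{ab}
b=(\Im\tau)^{-1}\Im p,\qquad a=\Re p-(\Re\tau)\,b
\end{equation}
give (1) and (2), and show that $d\beta-d\beta^\infty$ is exponentially small.
The assertion on $\omega$ follows from \eqref{betti}.

By \eqref{ab}, the $2n\times2n$ minors of $d\beta^\infty$ at $s_\ell$ are
rational functions of $\ell$. One of them is nonzero at $\ell=1$, so it has
absolute value at least $\ell^{-C}$ for large $\ell$. By (1), a bound of the
same form holds on a ball of radius $\ell^{-C'}$ around $s_\ell$. It also holds
there for $d\beta$. This gives the assertion on $\omega_P$.
\end{proof}

Take $\ell=C_0\log R$, with $C_0$ so large that $R^2e^{-c\ell}\le R^{-1}$ for
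the constant $c$ in (2). Write $U=U_\ell$, and let $U_1$ be the concentric ball
of half the radius. Write $F\lesssim G$ if $F\le(\log R)^CG$ for all large $R$.
By Lemma \ref{boundary}(3),
\begin{equation}\label{measure}
\mu(U_1)\gtrsim1.
\end{equation}

Let $\chi$ be as in the definition of instability. We choose parameters
according to the two cases of that definition.
\begin{enumerate}
\item[(a)] Let $e<hn/g$ be the generic rank of $\chi\beta^\infty$. Take
$\delta=0$ and $e/h<\nu<\nu_0=n/g$.
\item[(b)] Let $e\le hn/g$ be the generic dimension of the span in (b). Take
$\delta>0$ satisfying \eqref{delta}, which is possible since $n<g$. Take
$n/g<\nu<\nu_0$.
\end{enumerate}
In both cases, put $\rho=R^{-\nu}$. We have
\begin{equation}\label{exponents}
e<\nu h,\qquad0<\nu<\nu_0<1-\delta.
\end{equation}

\subsection{The auxiliary section}

Give $U\times\RR^{2g}/\Lambda$ the flat metric $R^2|ds|^2+|dx|^2$, and let
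$$Z=\{(s,j\beta(s)):s\in U_1,\ j\in J\}.$$

\begin{lem}\label{thin}
The $4\rho$-neighborhood of $Z$ meets each fiber in a set of Haar measure
$\lesssim R^{e-\nu h}$.
\end{lem}

\begin{proof}
Fix $s\in U$. A point of the neighborhood above $s$ is within $4\rho$ of
$j\beta(s')$ modulo $\Lambda$, for some $j\in J$ and some $s'$ with
$|s'-s|\le4\rho/R$. By Lemma \ref{boundary},
$$j\chi\beta(s')=R^2\chi\beta^\infty(s)+(j-R^2)\chi\beta^\infty(s)
+j\,d_s(\chi\beta^\infty)(s'-s)+O(\ell^C\rho^2+R^{-1}).$$
The error is $O(\rho)$. The third term has norm $\lesssim R\rho$. In case (a),
the second term is zero. In case (b), it has norm
$\lesssim R^\delta\le R\rho$.

In both cases, the second and third terms lie in a linear subspace that depends
only on $s$ and has dimension at most $e$. So the image of our set in
$\RR^h/\chi(\Lambda)$ lies in the $C\rho$-neighborhood of a ball of radius
$\lesssim R\rho$ and dimension at most $e$. Its Haar measure is
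$\lesssim R^e\rho^h$. The map $\chi$ pushes Haar measure forward to Haar
measure, and the lemma follows.
\end{proof}

By mollification, choose a smooth function $\varphi$ with values in $[0,1]$
that equals $1$ on the $\rho$-neighborhood of $Z$ and is supported in its
$4\rho$-neighborhood. We can arrange that its derivatives of order $i\le2$ in
the flat metric are $O(\rho^{-i})$. For large $R$, its support is compact in
$\pi^{-1}(U)$.

The real coordinates of $s$ are pluriharmonic, and $dd^cx$ is a constant
multiple of $dI_s\wedge dx$. Thus Lemma \ref{boundary} gives
$$\pm dd^c\varphi\lesssim\rho^{-2}\Omega.$$
Choose a rational number $\phi_0$ with $\rho^2\lesssim\phi_0\le\rho^2$ such
that $\phi=\phi_0\varphi$ satisfies $\pm dd^c\phi\le\Omega/2$.

By Lemma \ref{thin} and \eqref{exponents}, Lemma \ref{small} applies for large
$R$. It gives an integer $k\ge1$ and a nonzero section $f\in H^0(A,k\CL)$,
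effective for $k\wt\CL$, such that
\begin{equation}\label{norms}
\|f\|_v\le1\quad(v\nmid\infty),\qquad
\|f\|_v\le e^{k(\kappa-\phi)}\quad(v\mid\infty),\qquad
\kappa\lesssim\rho^2R^{e-\nu h}.
\end{equation}
The norms are those of $k\CLL$.

\subsection{Vanishing along the multiples}

For an abelian variety $B$ of dimension $g$ with semi-abelian reduction over a
number field, and an ample line bundle $M$ on $B$, let $\overline{\mathcal E}_B$
be the module of invariant $1$-forms on the N\'eron model. Give it the metrics
dual to the Riemann forms of $M$. We use the following two bounds for normalized
maximal slopes, where $h_{\mathrm{Fal}}$ is the stable Faltings height:
\begin{align}
\hat\mu_{\max}(\overline{\mathcal E}_B)
&\le(g+1)\bigl(h_{\mathrm{Fal}}(B)+\tfrac12\log h^0(B,M)\bigr)+C(g),
\label{slope1}\\
\hat\mu_{\max}(\Sym^T\overline{\mathcal E}_B)
&\le T\bigl(\hat\mu_{\max}(\overline{\mathcal E}_B)+C(g)\bigr).\label{slope2}
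\end{align}
See \cite[Prop.~4.7]{Gau1} and \cite[Thm.~7.1]{Gau2}. Both rest on the slope
method of Bost.

\begin{prop}\label{vanishing}
Assume that $\OH^{\,n+1}=0$. Then for every $j\in J$, the order $T$ of $f$
along $jP$ satisfies $T\gtrsim k\rho^2$.
\end{prop}

\begin{proof}
By the fundamental inequality \cite[Thm.~5.3.3]{YZ}, the essential minimum of
$\OH$ is zero. Choose a generic sequence $s_i\in S(\overline K)$ with
$\hat h(P(s_i))\to0$. By \cite[Thm.~5.4.3]{YZ}, its Galois orbits are
equidistributed in $S^\an$ for $\mu$.

The Faltings heights of the fibers are given by an adelic line bundle on $S$,
by \cite[Thm.~5.5.1]{YZ} applied to the principally polarized scheme
$(A\times_SA^\vee)^4$. So the height inequality \cite[Thm.~5.3.7(2)]{YZ} bounds
$h_{\mathrm{Fal}}(A_{s_i})$ from above, independently of $R$.

The leading term of $f$ along $jP$ is a nonzero section
$$f_T\in H^0\bigl(S,\ (jP)^*(k\CL)\otimes\Sym^T\pi_*\Omega^1_{A/S}\bigr).$$
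Let $s=s_i$, with $i$ so large that $f_T(s)\ne0$. Let $K'$ be a finite extension
of $K(s)$ over which $A_s$ has semi-abelian reduction. Measure $f_T(s)$ by the
metrics of $k\CLL$ and $\Sym^T\overline{\mathcal E}_{A_s}$. The height of
$jP(s)$ for $\CLL$ is $(j^2+R^2)\hat h(P(s))$. The degree of the line spanned by
$f_T(s)$ is at most the maximal slope. So \eqref{slope1} and \eqref{slope2} give
\begin{equation}\label{liouville}
0\le k(j^2+R^2)\hat h(P(s))+CT
+\sum_v\frac{[K'_v:\QQ_v]}{[K':\QQ]}\log\|f_T(s)\|_v.
\end{equation}

Let $v$ be finite. Translate $jP(s)$ to the origin. The canonical metric of the
translated line bundle is induced, on the identity component of the N\'eron
model, by its cubical extension, up to a constant factor (cf.\ \cite{MB}). On
the residue polydisc of the origin, it therefore has a generator of constant
norm. Cauchy's inequality and \eqref{norms} give $\|f_T(s)\|_v\le1$.

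Let $v$ be archimedean. Pull back by $z\mapsto jP(s)+\exp z$ to the Lie algebra,
with the norm $|z|$ given by the Riemann form. The line bundle $\CL$ then has a
holomorphic generator of norm $e^{-\pi|z|^2/2}$. Cauchy's inequality on the ball
$|z|\le1/R$ gives
$$\log\|f_T(s)\|_v\le T\log(CR)+\frac{\pi k}{2R^2}
+\sup_{|z|\le1/R}\log\|f(jP(s)+\exp z)\|_v.$$
The last term is always at most $k\kappa$. Suppose that $v$ comes from an
embedding that extends $\sigma$ and sends $s$ into $U_1$. By Lemma
\ref{boundary}(3), the ball has radius $\lesssim1/R$ in the coordinate $x$. As
$\nu<1$, it lies in the $\rho$-neighborhood of $Z$. So the last term is at most
$k(\kappa-\phi_0)$ at such a place.

Insert these bounds in \eqref{liouville}, and let $i\to\infty$ with $R$ and $f$
fixed. Equidistribution gives
$$0\le CT\log R+k\Bigl(\kappa+\frac\pi{2R^2}
-\frac{\phi_0\,\mu(U_1)}{[K:\QQ]}\Bigr).$$
By \eqref{measure}, $\phi_0\mu(U_1)\gtrsim\rho^2$. By \eqref{exponents} and
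\eqref{norms}, both $\kappa$ and $R^{-2}$ are smaller than $\rho^2$ by a positive
power of $R$. The result follows.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{main}]
Since $\OH$ is nef, $\OH^{\,n+1}\ge0$. Suppose that it is zero. Propositions
\ref{vanishing} and \ref{zero} give
$$R^{-2\nu}\lesssim R^{-2\nu_0}.$$
This is false for large $R$, because $\nu<\nu_0$. Hence $\OH^{\,n+1}>0$, and
$\OH$ is big by \cite[Thm.~5.2.2]{YZ}. For the height bound, apply
\cite[Thm.~5.3.7(1)]{YZ} to $\overline M$ and to the trivial line bundle with a
constant metric of positive degree.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cases}]
In case (1), let $\chi$ forget the first $t$ coordinates of $a$, so that
$h=2g-t$. The last $g-t$ rows of every $B_i$ vanish. By \eqref{ab},
$\chi\beta^\infty$ is independent of $\Re w$, so its rank is at most $2n-m$. The
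inequality $2n-m<(2g-t)n/g$ is equivalent to $gm>nt$. So (a) holds.

In case (2), let $\chi(a,b)=b$, so that $h=g$. Write
$\Im\tau_0(0)=\sum c_iB_i$ and $y_i=\Im w_i+c_i$. Then
$$\chi\beta^\infty=\Bigl(\sum y_iB_i\Bigr)^{-1}\Im p(0)$$
is a homogeneous function of degree $-1$ in the $n$ variables $y_i$. By Euler's
identity, it lies in the image of its differential. So (b) holds.

At a corner, the form $\theta$ in \eqref{betti} restricts on the section of the
nilpotent orbit to $-\sum_iB_ib\,dw_i$. It is injective exactly when the real
vectors $B_ib$ are linearly independent.
\end{proof}

\begin{proof}[Proof of Corollary \ref{curves}]
The limit Betti map is unstable by Theorem \ref{cases}. It is degenerate only if
$B_1b=0$, that is, if the first $t$ coordinates of $b$ vanish. In that case
$$p(0)\in\RR^g+\tau_0(0)\,(0\oplus\RR^{g-t}).$$
The right-hand side is the real span of the periods of the limit semi-abelian
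variety. So the limit of $P$ would lie in its maximal compact subgroup, which is
excluded. Theorem \ref{main} now applies.
\end{proof}

\end{document}
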